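\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\C}{\mathcal C}
\newcommand{\T}{\mathcal T}
\newcommand{\W}{\mathcal W}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\title{The asymmetry and rigidity of random groups\\ in the density model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a random group in Gromov's density model, at any density $0<d<1/2$, asymptotically almost surely has trivial outer automorphism group. This group was previously known to be finite. In fact, every non-trivial endomorphism is inner. We deduce this from a rigidity theorem: outside a set of presentations of vanishing probability, every non-trivial homomorphism between two of the groups is given, up to conjugation, by permuting and inverting the generators. We also determine the logarithmic asymptotics of the number of isomorphism classes in the model.
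\end{abstract}

\section{Introduction}

The density model of random groups was introduced by Gromov~\cite{Gromov}. Fix an integer $m\ge2$ and a real number $0<d<1/2$. Let $F$ be the free group on a set $S$ of $m$ generators, let $\C$ be the set of cyclically reduced words of length $\ell$, and let
\[
N=\lfloor(2m-1)^{d\ell}\rfloor .
\]
Choose $R=(r_1,\dots,r_N)$ uniformly from $\C^N$. The random group at density $d$ is $G_R=\langle S\mid R\rangle$. A property holds \emph{asymptotically almost surely} (a.a.s.) if its probability tends to $1$ as $\ell\to\infty$. The group $G_R$ is a.a.s.\ infinite, torsion-free and hyperbolic, whereas for $d>1/2$ it would have at most two elements~\cite{Gromov,Oll04}.

Since the work of Erd\H{o}s and R\'enyi~\cite{ER} on graphs, many random structures have been shown to have no symmetry. A group always has its inner automorphisms, so the corresponding question is whether $\Out(G_R)$ is trivial. The best result we know of is due to Dahmani, Guirardel and Przytycki.

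\begin{thm}[\cite{DGP}]\label{thm:dgp}
A.a.s.\ every action of $G_R$ on a simplicial tree has a fixed point, and $\Out(G_R)$ is finite.
\end{thm}

A stronger question is whether a random group determines its generators. Call an automorphism of $F$ a \emph{relabelling} if it permutes $S\cup S^{-1}$. Kapovich, Schupp and Shpilrain~\cite{KSS} proved that generic one-relator groups have no outer automorphisms, and that two of them are isomorphic only if a relabelling induces an isomorphism. This phenomenon is called \emph{isomorphism rigidity}. Kapovich and Schupp~\cite{KS} proved it for random quotients of the modular group, and conjectured it for quotients of $F$ by any fixed number of random relators. To our knowledge, neither question has been answered at any positive density.

We answer both at every density. A homomorphism is \emph{trivial} if its image is $\{1\}$.

\begin{thm}\label{thm:asym}
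Fix $m\ge2$ and $0<d<1/2$.
\begin{enumerate}
\item[(a)] A.a.s.\ every non-trivial endomorphism of $G_R$ is an inner automorphism. In particular, $\Out(G_R)$ is trivial.
\item[(b)] If $R'$ is an independent copy of $R$, then a.a.s.\ every homomorphism $G_R\to G_{R'}$ is trivial.
\item[(c)] The groups $G_R$, $R\in\C^N$, fall into $(2m-1)^{(1-d+o(1))\ell N}$ isomorphism classes.
\end{enumerate}
\end{thm}

We derive Theorem~\ref{thm:asym} from the following more general result.

\begin{thm}\label{thm:rigid}
Fix $m\ge2$ and $0<d<1/2$. There are sets $\T=\T_\ell\subseteq\C^N$ with $R\in\T$ a.a.s., and numbers $\eps=\eps_\ell\to0$, with the following property. For all $R,R'\in\T$ and every non-trivial homomorphism $\psi\colon G_R\to G_{R'}$, there are a relabelling $\pi$ and an element $\gamma\in G_{R'}$ such that
\[
\psi(s)=\gamma\,\pi(s)\,\gamma^{-1}\qquad\text{for all }s\in S.
\]
Moreover, for all but at most $\eps N$ relators $r$ of $R$, the word $\pi(r)$ is a cyclic permutation of a relator of $R'$ or of its inverse.
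\end{thm}

\noindent{\em Remark.}
(a) In Theorem~\ref{thm:rigid}, $R'$ may depend on $R$ in any way. If $\psi$ is an isomorphism, then $\pi$ maps the normal closure of $R$ onto that of $R'$. Thus isomorphism rigidity holds in the density model.

(b) The proof needs a large number of relators. It does not address the conjecture of~\cite{KS} for a fixed number of relators.

\medskip
{\bf Other related work.}
Our strategy has a parallel in the work of Brick, Gao and Southwell~\cite{BGS} on the symmetry of random graphs with given degrees. They divide the candidate symmetries into two classes. One class is unsuited to a union bound, and is excluded all at once by structural properties of the random graph. For the other class a first moment argument succeeds, as in McKay and Wormald~\cite{MW}, because a symmetry makes one part of the graph determine another. We make such a division for homomorphisms, with the letters of the relators in the role of edges.

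Several ideas are borrowed. Our structural lemma is a quantitative version of Theorem~\ref{thm:dgp} for hyperbolic graphs, and the idea of finding relators in large languages of blocks is from~\cite{DGP}. The count of forced letters in a van Kampen diagram is due to Gromov and Ollivier~\cite{Gromov,Oll04}. We use an adaptive form of the deletion method of R\"odl and Ruci\'nski~\cite{RR}. The last step uses a count of words readable in a subgroup graph, in the manner of Arzhantseva and Ol'shanskii~\cite{AO}, and a theorem from~\cite{KSS}.

\section{Preliminaries and notation}

Put $q=2m-1$ and fix distinct $a,b\in S$. Let $\Omega_t$ be the set of reduced words of length $t$ that begin and end with $a$. Then $|\C|=\Theta(q^\ell)$ and $|\Omega_t|=\Theta(q^t)$. For $Q\subseteq\C$, let $G_Q=\langle S\mid Q\rangle$, and let $|x|_Q$ be the word length of $x$ in $G_Q$. We write $\|x\|$ for the cyclically reduced length of $x\in F$. For an endomorphism $\varphi$ of $F$, put $|\varphi|=\max_{s\in S}|\varphi(s)|$.

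We always assume that $\ell$ is large. Implicit constants and rates of convergence depend only on $m$, $d$ and the constant $C$ below. In particular, they are uniform over presentations and homomorphisms.

In a graph, let $(y\cdot z)_x=\frac12(\dist(x,y)+\dist(x,z)-\dist(y,z))$. The graph is \emph{$\delta$-hyperbolic} if $(y\cdot z)_x\ge\min\{(y\cdot v)_x,(v\cdot z)_x\}-\delta$ for all vertices $x,y,z,v$. Equivalently,
\begin{equation}\label{four}
\dist(x,v)+\dist(y,z)\le\max\{\dist(x,y)+\dist(z,v),\ \dist(x,z)+\dist(y,v)\}+2\delta .
\end{equation}

\begin{thm}[Gromov, Ollivier~\cite{Gromov,Oll04,Oll05,Oll07}]\label{thm:oll}
There is a positive integer $\delta=O(\ell)$ such that a.a.s.\ $R$ has the following property.
\begin{enumerate}
\item[(T1)] The relators are distinct, $G_R$ is infinite and torsion-free, and its Cayley graph is $\delta$-hyperbolic. Every reduced van Kampen diagram $D$ over $R$ satisfies $|\partial D|\ge(\frac12-d)\ell|D|$, where $|D|$ is its number of faces.
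\end{enumerate}
\end{thm}

In a torsion-free hyperbolic group the centralisers of non-trivial elements are cyclic. Hence roots are unique: $x^j=y^j$ with $j\ne0$ implies $x=y$.

The next statement combines the genericity of strictly minimal words~\cite{KSS} with Whitehead's peak reduction~\cite[Proposition~I.4.17]{LS}.

\begin{thm}[\cite{KSS}]\label{thm:kss}
All but $o(|\C|)$ words $r\in\C$ have the following property. Every automorphism $\varphi$ of $F$ with $\|\varphi(r)\|=\ell$ is a relabelling composed with an inner automorphism.
\end{thm}

\begin{lemma}\label{lem:kernel}
The kernel of a non-trivial homomorphism from $F$ to a torsion-free hyperbolic group contains $o(|\C|)$ words of $\C$.
\end{lemma}

\begin{proof}
Take $s\in S$ outside the kernel and $t\in S\setminus\{s\}$. The words $u=tst$ and $v=ts^{-1}t$ have different images. Fix $J$. By uniqueness of roots, the words $u^iv^{J-i}$, $0\le i\le J$, have pairwise different images.

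Cut a uniform $r\in\C$ into consecutive segments of length $3J$ and a remainder. A.a.s.\ some segment is one of these $J+1$ words. Condition on the position of the first such segment and on all letters outside it. The $J+1$ words have the same first and last letters, so they are equally likely. At most one of them puts $r$ in the kernel. The proportion in question is thus at most $1/(J+1)+o(1)$, and $J$ is arbitrary.
\end{proof}

We now set up the counting of diagrams. Given an integer constant $C\ge1$, put
\[
\theta=\tfrac12(\tfrac12-d),\qquad K=\lceil2/\theta\rceil C,\qquad K'=\lceil2K/\theta\rceil .
\]
A \emph{$C$-diagram} is a reduced van Kampen diagram with at most $K'$ faces, labelled by words of $\C$, whose boundary cycle is divided into $k\in\{2,3,4\}$ consecutive paths. These paths are its \emph{sides}, and each must be labelled by a reduced word of length at most $K\ell$. The diagram need not be a disc. If $R'$ satisfies (T1), then any $k$ such words with trivial product in $G_{R'}$ are the sides of a $C$-diagram over $R'$: take a diagram with fewest faces.

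Each edge has two \emph{shores}, and each shore lies on a face or on a side. An \emph{arc} is a maximal path whose inner vertices have degree two and are not ends of sides. Only ends of sides can have degree one, so Euler's formula shows that there are $O(1)$ arcs.

Let $Q\subseteq\C$ with $|Q|\le\ell$. A face is \emph{old} if its label is in $Q$, and \emph{new} otherwise. A \emph{cluster} is a set $U$ of new faces that shares no edge with any other new face. List the distinct labels in $U$ as $\rho_1,\dots,\rho_J$, with multiplicities $\mu_1\ge\dots\ge\mu_J$, and put $\mu_{J+1}=0$. The \emph{shape} of a diagram with a cluster $U$ records
\begin{itemize}
\item the plane complex, its sides, and the starting point and direction of each face label;
\item the labels of the old faces;
\item the set $U$, and for each face of $U$ the index $i$ of its label $\rho_i$.
\end{itemize}
It does not record the words $\rho_i$ or the labels of the sides. There are $O(1)$ arcs, each of length $O(\ell)$, so for each $Q$ there are $\ell^{O(1)}$ shapes.

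\begin{lemma}\label{lem:count}
Let $U$ be a non-empty cluster, and declare some of the sides \emph{known}. Let $e$ be the number of edges between $U$ and old faces or known sides, and let $e'$ be the number of edges between $U$ and the other sides. There are integers $u_1,\dots,u_J$, depending only on the shape and on which sides are known, such that:
\begin{enumerate}
\item[(a)] given the shape and the labels of the known sides, there are at most $2^jq^{u_j}$ possibilities for $(\rho_1,\dots,\rho_j)$;
\item[(b)] $\sum_{j=1}^J(\mu_j-\mu_{j+1})(u_j-j\ell/2)\le(e'-e)/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
A shore on a face of $U$ has \emph{position} $(i,p)$ if it carries the $p$th letter of $\rho_i$. Order positions lexicographically. The two shores of an edge never have the same position, since then either the diagram would not be reduced or a letter would equal its inverse.

Call a position \emph{forced} if some shore with that position is opposite an old face, a known side, or a shore with an earlier position. Let $u_j$ be the number of unforced positions $(i,p)$ with $i\le j$. Choose the letters in order. A forced letter is determined. Any other letter has at most $q$ values, or at most $2q$ if it begins a word. This proves (a).

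By summation by parts, $\sum_j(\mu_j-\mu_{j+1})u_j$ is the number of shores on $U$ with unforced position. There are $(\ell|U|-e-e')/2$ edges with both shores on $U$, and each has at most one such shore. The remaining edges contribute at most $e'$. Since $\sum_j(\mu_j-\mu_{j+1})j=|U|$, part (b) follows.
\end{proof}

To prove Theorem~\ref{thm:rigid}, we divide the homomorphisms $G_R\to G_{R'}$ according to whether, after conjugation, they send all words of length at most $\ell$ to elements of length $O(\ell)$. Those that do not are excluded by a structural property of $R$. Those that do have only $q^{O(\ell)}$ descriptions. For them, a first moment argument over shapes shows that almost every relator of $R$ is sent to a single relator of $R'$. This forces the homomorphism to come from a relabelling.

\section{Rigidity: proof of Theorem~\ref{thm:rigid}}

A \emph{$C$-lift} of $\psi\colon G_R\to G_{R'}$ is an endomorphism $\varphi$ of $F$ that induces $\psi$ and satisfies
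\[
|\varphi|\le C\ell,\qquad |\varphi(w)|_{R'}\le C\ell\quad\text{whenever }|w|\le\ell .
\]

\begin{lemma}\label{lem:structure}
There is a constant $C_1$ such that a.a.s.\ $R$ has the following property.
\begin{enumerate}
\item[(T2)] For every $R'$ satisfying (T1), every homomorphism $G_R\to G_{R'}$ is conjugate to one that has a $C_1$-lift.
\end{enumerate}
\end{lemma}

Given $\varphi$ and $Q$, let $g(w)$ be the lexicographically first shortest word that equals $\varphi(w)$ in $G_Q$. Given a parameter $\lambda$, a \emph{splitting} is a tuple of integers $(t_1,\dots,t_k)$ with $k\in\{3,4\}$, $t_i\ge\lambda^2$ and $\sum_it_i=\ell$. It factors each $r\in\C$ as $r=w_1\cdots w_k$ with $|w_i|=t_i$.

We say that $r$ is \emph{sent to} $\rho\in\C$ if $\varphi(r)$ is conjugate to $\rho^{\pm1}$ in $G_Q$, and the words $g(w_i)$ can be cut into subwords as $g(w_i)=A_iP_iB_i$ so that
\begin{equation}\label{sent}
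|P_i|=t_i+O(\lambda),\qquad |B_iA_{i+1}|_Q=O(\lambda)\qquad(i\bmod k).
\end{equation}
The implicit constants here are the uniform ones supplied by the proof of the next lemma.

\begin{lemma}\label{lem:moment}
Fix $C$. There is a set $\T(C)\subseteq\C^N$, with $R\in\T(C)$ a.a.s., that has the following property. Let $R,R'\in\T(C)$, and let $\varphi$ be a $C$-lift of a non-trivial homomorphism $G_R\to G_{R'}$. Put $\lambda=\ell^{1/10}$. Then there is $Q\subseteq R'$ such that, for every splitting:
\begin{enumerate}
\item[(a)] $|g(w)|\le K\ell$ whenever $|w|\le\ell$;
\item[(b)] all but $o(|\C|)$ words of $\C$ are sent to some word;
\item[(c)] all but $o(N)$ relators of $R$ are sent to relators of $R'$;
\item[(d)] at least $|\C|q^{-4\lambda}$ words of $\C$ have some word sent to them.
\end{enumerate}
If $|\varphi|\le\ell^{1/4}$, then (a)--(d) also hold with $\lambda=\ell^{1/3}$ and $Q=\emptyset$.
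\end{lemma}

\subsection{Proof of Lemma~\ref{lem:structure}}

Fix an integer $h>4/d$. Put $t_0=\lfloor\ell/(h+1)\rfloor$, $t=\ell-ht_0$ and $\Omega=\Omega_{t_0}$. A reduced word of length $t$ is \emph{admissible} if it neither begins nor ends with $a^{-1}$. A.a.s.\ the following holds.

\begin{quote}
$(*)$ Take any digraph on a non-empty subset of $\Omega$, loops allowed, with minimum out-degree at least $|\Omega|/20$. For every vertex $w_0$ and every admissible $u$, there is a directed walk $w_0,w_1,\dots,w_h$ with $uw_1\cdots w_h\in R$.
\end{quote}

Indeed, these words are cyclically reduced. A given relator has the required form with probability at least $(|\Omega|/20)^h/|\C|=\Theta(q^{-t})$. There are $\exp(O(q^{2t_0}))$ choices of the digraph, $w_0$ and $u$, and $q^{2t_0}=o(Nq^{-t})$. So the union bound gives $(*)$.

Assume $(*)$. Let $R'$ satisfy (T1), and let $\psi\colon G_R\to G_{R'}$ be a homomorphism. Through $\psi$, the group $F$ acts on the Cayley graph of $G_{R'}$, and the relators of $R$ act trivially. Choose a vertex $x$ minimising $\sum_{w\in\Omega}\dist(x,wx)$. Write $L(w)=\dist(x,wx)$ and $\Delta=100\delta$. For a vertex $y$, let $p^{\pm}(y)$ be the proportion of $w\in\Omega$ with $(y\cdot w^{\pm1}x)_x\ge2\Delta$. We claim that
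\begin{equation}\label{median}
p^+(y)+p^-(y)\le1.1 .
\end{equation}
We may assume $\dist(x,y)\ge2\Delta$. Let $x'$ be at distance $\Delta$ from $x$ on a geodesic to $y$. If $(y\cdot z)_x\ge2\Delta$, then $(x'\cdot z)_x\ge\Delta-\delta$, and so $\dist(x',z)\le\dist(x,z)-\Delta+2\delta$. Suppose that $(y\cdot z)_x\ge2\Delta$ holds for exactly $i$ of the two choices $z=wx$ and $z=w^{-1}x$. Then
\[
\dist(x',wx')\le L(w)+2\Delta(1-i)+6\delta .
\]
For $i\le1$ this follows from the triangle inequality. For $i=2$ we have $L(w)\ge2\Delta$, and it follows from~\eqref{four}, which gives
\[
\dist(x',wx')+L(w)\le\max\{2\Delta,\,2L(w)-2\Delta+4\delta\}+2\delta.
\]
Averaging over $w$ and using the choice of $x$ proves~\eqref{median}.

Call $w\in\Omega$ \emph{long} if $L(w)>5\Delta$. Suppose that at least $0.95|\Omega|$ words are long. Write $w\to w'$ if $(w^{-1}x\cdot w'x)_x<2\Delta+\delta$. We find a non-empty set of long words on which this digraph has minimum out-degree at least $|\Omega|/20$.

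If every word has at least $0.1|\Omega|$ out-neighbours, take all long words. Otherwise there is a vertex $y$ with $(y\cdot wx)_x\ge2\Delta+\delta$ for at least $0.9|\Omega|$ words $w$. By~\eqref{median}, at least $0.65|\Omega|$ of these words are long and satisfy $(y\cdot w^{-1}x)_x<2\Delta$. Hyperbolicity gives $w\to w'$ for all $w,w'$ among them, so we take these.

Apply $(*)$ with $u=b^t$, and then with $u=b^{-t}$ starting from the end of the first walk. We obtain long words $w_1\to\dots\to w_{2h}$ whose product acts trivially. The points $x_i=w_1\cdots w_ix$ satisfy
\[
\dist(x_{i-1},x_i)>5\Delta,\qquad (x_{i-1}\cdot x_{i+1})_{x_i}<2\Delta+\delta .
\]
By induction, $(x_0\cdot x_{i+1})_{x_i}<2\Delta+2\delta$. Indeed, the previous case gives $(x_0\cdot x_{i-1})_{x_i}>3\Delta-2\delta$, and hyperbolicity at $x_i$ gives the next case. Hence $\dist(x_0,x_i)$ is strictly increasing, which contradicts $x_{2h}=x_0$.

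So at least $|\Omega|/20$ words are not long. Applying $(*)$ to the complete digraph on them gives $L(u)\le5h\Delta$ for every admissible $u$.

Call $w\in F$ \emph{small} if $L(w)=O(\ell)$. Let $v,v'$ be reduced words of equal length at most $t-2$. If neither begins with $a^{-1}$, then they can be extended by a common suffix to admissible words, so $vv'^{-1}$ is small. Similarly, $v^{-1}v'$ is small if neither ends with $a^{-1}$. This covers all words of length two except $a^{\pm2}$, and $a^2=(ab)(b^{-1}a)$. Any reduced word of even length at most $2t-8$ takes the form $vv'^{-1}$ above once two suitable letters are added at each end, so it is small. Taking products of $O(1)$ such words, every word of even length at most $\ell+2$ is small.

Finally, let $y=ax$, and let $z$ be a vertex nearest to the midpoint of a geodesic from $x$ to $y$. Let $|w|\le\ell$. If $|w|$ is even, then $w$ and $a^{-1}wa$ are small, so $w$ fixes $x$ and $y$ up to $O(\ell)$. If $|w|$ is odd, then $a^{-1}w$ and $wa$ are small, so $w$ swaps them up to $O(\ell)$. In both cases $wz$ is within $\dist(x,y)/2+O(\ell)$ of both $x$ and $y$. By~\eqref{four}, $\dist(z,wz)=O(\ell)$. Choosing shortest words for the elements $z^{-1}\psi(s)z$ gives the required lift. \qed

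\subsection{Proof of Lemma~\ref{lem:moment}}

Let $\lambda\in\{\ell^{1/10},\ell^{1/3}\}$. In Steps 1 and 2, $\varphi$ ranges over all $q^{O(\ell)}$ endomorphisms of $F$ with $|\varphi|\le C\ell$, and $Q$ ranges over all subsets of $\C$ of size at most $\ell$.

Fix $\varphi$, $Q$, a splitting and a shape $\sigma$. A word $r\in\C$ \emph{realises} $\sigma$ if some $C$-diagram with sides $g(w_1),\dots,g(w_k)$ has shape $\sigma$, where the cluster consists of all its new faces. If the first $j$ labels of this cluster can be $\rho_1,\dots,\rho_j$, we say that $r$ \emph{fits} $(\rho_1,\dots,\rho_j)$. These notions do not involve $R$ or $R'$.

\medskip
\noindent{\em Step 1: a property of the target.}
Let $\W(\varphi,Q)$ consist of the following functions on $\C^j$, for $1\le j\le K'$.
\begin{itemize}
\item For each splitting and shape, the function $W$ that counts the words $r\in\C$ fitting a given tuple, and the function $\min\{W,1\}$.
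\item The indicator of the following set $\mathcal L_j$. A tuple is in $\mathcal L_j$ if it consists of the first $j$ labels of a cluster in a two-sided $C$-diagram, the first side is $g(w)$ for some $|w|\le\theta\ell$, and $u_j\le j\ell/2$ when only that side is known.
\end{itemize}
There are at most $M=\ell^{O(1)}$ such functions. By Lemma~\ref{lem:count}(a),
\begin{equation}\label{Lj}
|\mathcal L_j|\le\ell^{O(1)}q^{\theta\ell+j\ell/2}.
\end{equation}
For a function $W$ on $\C^j$, put $\overline W=(N/|\C|)^j\sum_{\rho\in\C^j}W(\rho)$. Call $Q\subseteq R$ a \emph{$\lambda$-closure} of $\varphi$ in $R$ if $|Q|\le\ell$ and
\begin{equation}\label{closure}
\sum_{\text{distinct }\rho_1,\dots,\rho_j\in R\setminus Q}W(\rho_1,\dots,\rho_j)\le q^\lambda\,\overline W\qquad\text{for all }W\in\W(\varphi,Q).
\end{equation}
We show that a.a.s.\ $R$ has the following property.
\begin{enumerate}
\item[(T3)] Every $\varphi$ has an $\ell^{1/10}$-closure in $R$. If $|\varphi|\le\ell^{1/4}$, then $\emptyset$ is an $\ell^{1/3}$-closure of $\varphi$.
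\end{enumerate}
By Markov's inequality, the second assertion fails with probability at most $q^{O(\ell^{1/4})}Mq^{-\ell^{1/3}}=o(1)$.

For the first, fix $\varphi$ and let $\lambda=\ell^{1/10}$. For $I\subseteq\{1,\dots,N\}$, put $Q_I=\{r_i:i\in I\}$ and $Z_0(I)=1$. When $|I|+TK'\le\ell$, define recursively
\[
Z_T(I)=\sum_{0\ne W\in\W(\varphi,Q_I)}\ \sum_{\text{distinct }i_1,\dots,i_j\notin I}
\frac{W(r_{i_1},\dots,r_{i_j})}{\overline W}\,Z_{T-1}(I\cup\{i_1,\dots,i_j\}).
\]
By induction on $T$, the expectation of $Z_T(I)$ given $(r_i)_{i\in I}$ is at most $M^T$. Take $T=\lfloor\ell/K'\rfloor$. If the relators are distinct and $\varphi$ has no closure, then~\eqref{closure} fails at every stage of the recursion, so $Z_T(\emptyset)\ge q^{\lambda T}$. This has probability at most $(Mq^{-\lambda})^T=q^{-\Theta(\ell^{11/10})}$. The union bound over $\varphi$ proves (T3).

\medskip
\noindent{\em Step 2: a property of the source.}
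For each $\varphi$, $Q$ and splitting, call the following subsets of $\C$ \emph{test sets}.
\begin{itemize}
\item For a set of shapes, the words that realise one of them.
\item For a shape and a set of at most $Nq^{-3\lambda}$ tuples in $\C^j$, the words that fit one of the tuples.
\end{itemize}
There are at most $\exp(\ell^{O(1)}Nq^{-3\lambda})$ test sets in all. We claim that a.a.s.\ the following holds for both values of $\lambda$.
\begin{enumerate}
\item[(T4)] Every test set $Z$ satisfies $\bigl|\,|R\cap Z|/N-|Z|/|\C|\,\bigr|\le q^{-\lambda}/2$.
\end{enumerate}
Indeed, by Hoeffding's inequality each test set fails with probability at most $2\exp(-Nq^{-2\lambda}/2)$.

Let $\T(C)$ be the set of tuples satisfying (T1), (T3) and (T4). The rest of the proof is deterministic. Take $R,R',\varphi$ as in the lemma, and let $Q$ be a $\lambda$-closure of $\varphi$ in $R'$. By (T3), it suffices to prove (a)--(d) for every such $Q$.

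\medskip
\noindent{\em Step 3: proof of (a).}
By~\eqref{Lj}, the right side of~\eqref{closure} for the indicator of $\mathcal L_j$ is at most $\ell^{O(1)}q^{\lambda+\theta\ell-2\theta j\ell}<1$. So no tuple of distinct relators of $R'\setminus Q$ lies in $\mathcal L_j$.

We show that $|g(w)|=|\varphi(w)|_{R'}$ whenever $|w|\le\theta\ell$. This gives (a), by cutting a longer word into at most $\lceil2/\theta\rceil$ pieces.

Let $w$ be a shortest counterexample. Removing its last letter shows that $P=g(w)$ has length at most $2C\ell$. Let $P'$ be a shortest word equal to $P$ in $G_{R'}$, so that $|P'|<|P|$. Take a $C$-diagram over $R'$ with sides $P$ and $P'^{-1}$. It has a new face, because $P$ is geodesic in $G_Q$. Declare only the first side known. It suffices to find a non-empty cluster with $e'\le e$. For then Lemma~\ref{lem:count}(b) gives some $j$ with $u_j\le j\ell/2$, and hence a tuple in $\mathcal L_j$.

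Group the new faces into components under adjacency across edges. If some component shares no edge with the second side, it is a cluster with $e'=0$.

Otherwise let $U$ consist of all new faces. Call a shore \emph{marked} if it lies on $U$ or on the second side. Delete the open faces of $U$ and the open edges with two marked shores. The remaining complex contains the path $P$. Its complement in the sphere is connected, because every component of $U$ was joined to the outer region. Its components are therefore simply connected, and every closed path in it has trivial label in $G_Q$.

The edges with exactly one marked shore have not been deleted, and there are at most $|P'|-e'+e$ of them. They form the sum modulo $2$ of the second side and the boundaries of the faces of $U$. So they contain a path, possibly of length zero, between the ends of $P$. Its label equals $P$ in $G_Q$, whence $|P|\le|P'|-e'+e$. Thus $e'<e$, and (a) is proved.

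\medskip
\noindent{\em Step 4: popular shapes have one new label.}
Fix a splitting. For each $r\in R$ we have $\varphi(r)=1$ in $G_{R'}$. By (a), we may choose a $C$-diagram over $R'$ with sides $g(w_1),\dots,g(w_k)$. Take all its new faces as the cluster. Call a shape \emph{popular} if it is chosen for at least $Nq^{-\lambda}$ relators. There are $\ell^{O(1)}$ shapes, so all but $o(N)$ relators have a popular shape.

Let $\sigma$ be a popular shape with $J\ge1$ new labels. Let $u_j$ be the numbers from Lemma~\ref{lem:count} when all sides are known, and let $u'_j$ be those when no side is known. Adding the two instances of Lemma~\ref{lem:count}(b), the edges on the sides cancel and we get
\begin{equation}\label{sum}
\sum_{j=1}^J(\mu_j-\mu_{j+1})(u_j+u'_j-j\ell)\le0 .
\end{equation}

For $j\le J$, consider the pairs $(r,\rho)$ in which $r\in\C$ fits $\rho$, and $\rho$ is a $j$-tuple of distinct relators of $R'\setminus Q$. Let $X_j$ be the number of such pairs, and let $Y_j$ be the number of tuples $\rho$ that occur in them. By~\eqref{closure} and Lemma~\ref{lem:count}(a),
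\begin{equation}\label{upper}
X_j\le q^{\ell+u_j-(1-d)j\ell+O(\lambda)},\qquad
Y_j\le q^{u'_j-(1-d)j\ell+O(\lambda)} .
\end{equation}
Popularity gives $X_j\ge Nq^{-\lambda}$ and $Y_j\ge1$. If $Y_j\le Nq^{-3\lambda}$, then the words fitting these $Y_j$ tuples form a test set containing at least $Nq^{-\lambda}$ relators of $R$. By (T4) for $R$,
\begin{equation}\label{either}
Y_j>Nq^{-3\lambda}\qquad\text{or}\qquad X_j\ge|\C|q^{-\lambda}/2 .
\end{equation}
Since $d<1/2$, in both cases $X_jY_j\ge N^2q^{-4\lambda}$. Comparing this with~\eqref{upper} gives
\[
u_j+u'_j-j\ell\ge(1-2d)(j-1)\ell-O(\lambda).
\]
The coefficients $\mu_j-\mu_{j+1}$ in~\eqref{sum} are non-negative, their sum is at most $K'$, and the last is at least $1$. Hence $J=1$ and $u_1+u'_1\le\ell$.

Now~\eqref{upper} gives $X_1Y_1\le N^2q^{O(\lambda)}$, which excludes the second case of~\eqref{either}. So $Y_1>Nq^{-3\lambda}$. Let $\mathcal P$ be the set of all $\rho\in\C$ that are fitted by some word, for the shape $\sigma$. By~\eqref{closure} we have $Y_1\le q^\lambda N|\mathcal P|/|\C|$, and therefore
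\begin{equation}\label{many}
|\mathcal P|\ge|\C|q^{-4\lambda}.
\end{equation}

\medskip
\noindent{\em Step 5: popular shapes have one new face.}
Let $f$ be a new face of $\sigma$. Suppose an arc of length $p$ has one shore on $f$ and the other on a face, possibly $f$ itself. Each of its edges forces a position even when no side is known, and each position is counted at most twice. So $|\mathcal P|\le2q^{\ell-p/2}$, and $p=O(\lambda)$ by~\eqref{many}.

Let $e_i$ be the number of edges between $f$ and side $i$. Since there are $O(1)$ arcs, $\sum_ie_i=\ell-O(\lambda)$. The word $w_i$ determines $e_i$ letters of the label of $f$, so $|\mathcal P|\le4q^{t_i+\ell-e_i}$. By~\eqref{many}, $e_i\le t_i+O(\lambda)$. As $\sum_it_i=\ell$, we conclude that
\[
e_i=t_i+O(\lambda)>0\qquad\text{for every }i .
\]

Suppose there were two new faces. The outer region is a disc in the sphere, bounded by the sides in order. Choose in it a point near each of the first three sides, and a fourth point joined to these three. Join the centre of each of the two faces to each of the three points, through an edge shared with the corresponding side. This can be done without crossings, and embeds $K_{3,3}$ in the sphere, which is impossible. So $f$ is the only new face.

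\medskip
\noindent{\em Step 6: proof of (b)--(d).}
Suppose $r$ fits $\rho$ for the shape $\sigma$. We check that $r$ is sent to $\rho$. There is just one new face, so $\varphi(r)$ is conjugate to $\rho^{\pm1}$ in $G_Q$.

The edges shared by $f$ and the sides occur in the same cyclic order on $\partial f$ and on the boundary of the diagram. Between consecutive shared edges, these two cycles enclose only old faces, so the two subpaths have equal labels in $G_Q$. Let $P_i$ be the part of side $i$ from its first shared edge to its last, and write $g(w_i)=A_iP_iB_i$.

In $G_Q$, the word $B_iA_{i+1}$ equals the label of a subpath of $\partial f$ with no shared edge. That subpath has length $O(\lambda)$. Similarly, $P_i$ equals the label of a subpath of length $e_i+O(\lambda)$. Since $P_i$ is geodesic in $G_Q$, we get $e_i\le|P_i|\le e_i+O(\lambda)$. This proves~\eqref{sent}.

A word $r$ that realises a shape with no new face has $\varphi(r)=1$ in $G_Q$, and hence in $G_{R'}$. By Lemma~\ref{lem:kernel} there are $o(|\C|)$ such words, and by (T4) they include $o(N)$ relators of $R$. So for all but $o(N)$ relators, the chosen shape is popular and has a new face. This proves (c). Applying (T4) to the set of these shapes proves (b). At least one such shape exists, so~\eqref{many} proves (d). \qed

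\subsection{Completing the proof}

Let $K_1$ be the value of $K$ for $C=C_1$, and put $C_2=C_1+2K_1$. Let $\T$ consist of the tuples in $\T(C_1)\cap\T(C_2)$ that satisfy (T2). Take $R,R'\in\T$ and a non-trivial homomorphism $\psi\colon G_R\to G_{R'}$.

\begin{lemma}\label{lem:short}
Some conjugate of $\psi$ has a $C_2$-lift $\varphi$ with $|\varphi|\le\ell^{1/4}$.
\end{lemma}

\begin{proof}
By (T2) we may assume that $\psi$ has a $C_1$-lift $\varphi_0$. Apply Lemma~\ref{lem:moment} to $\varphi_0$ with $\lambda=\ell^{1/10}$, and let $Q$ and $g$ be as there.

For any splitting, the products $w_1\cdots w_k$ with $w_i\in\Omega_{t_i}$ form a proportion of $\C$ bounded away from zero. So~\eqref{sent} holds a.a.s.\ for independent uniform $w_i\in\Omega_{t_i}$. We use the following consequence of independence. If two independent random points of a metric space are a.a.s.\ within $O(\lambda)$ of each other, then both are a.a.s.\ within $O(\lambda)$ of one fixed point. To see this, fix a suitable value of the second point.

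Put $\xi(w)=|g(w)|-|w|$. Subwords of $g(w)$ are geodesic in $G_Q$, so~\eqref{sent} gives
\begin{equation}\label{excess}
|B_i|=|A_{i+1}|+O(\lambda),\qquad \xi(w_i)=|A_i|+|A_{i+1}|+O(\lambda).
\end{equation}
For $k=4$ it follows that a.a.s.\ $\xi(w_1)+\xi(w_3)=\xi(w_2)+\xi(w_4)+O(\lambda)$. By independence, each $\xi(w_i)$ is a.a.s.\ within $O(\lambda)$ of a number $\xi_{t_i}$, and these four numbers satisfy the same relation. Interchanging $t_1$ and $t_2$ in the splitting and subtracting gives $\xi_{t_1}=\xi_{t_2}+O(\lambda)$.

Let $n=2\lceil\lambda^2\rceil$ and $t=\ell-2n-1$. Apply this to the splittings
\[
(n,\,n+1,\,n,\,\ell-3n-1)\qquad\text{and}\qquad(n,\,t,\,n/2,\,n/2+1).
\]
We obtain one number $\xi_*$ such that a.a.s.\ $\xi(w)=\xi_*+O(\lambda)$, for $w$ uniform in any of $\Omega_n$, $\Omega_{n+1}$ and $\Omega_t$.

Now take $k=3$, with lengths $n,n+1,t$ in either cyclic order. Solving~\eqref{excess} shows that a.a.s.\ all $A_i$ and $B_i$ have length $\xi_*/2+O(\lambda)$. Let $A(w)$ and $B(w)$ be a prefix and a suffix of $g(w)$ whose lengths are as close as possible to $\xi_*/2$. These depend on $w$ alone, and a.a.s.\ $A(w_i)$ and $B(w_i)$ differ from $A_i$ and $B_i$ by $O(\lambda)$ letters.

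By~\eqref{sent}, for independent $w,w'$ of any two different lengths among $n,n+1,t$, the points $B(w)^{-1}$ and $A(w')$ of $G_Q$ are a.a.s.\ at distance $O(\lambda)$. These six relations join the six random points in a single cycle. Hence one element $\alpha\in G_Q$ is a.a.s.\ within $O(\lambda)$ of each of them. We may take $\alpha$ to be a value of $A(w')$, so $|\alpha|_Q\le K_1\ell$. Using~\eqref{sent} again,
\[
|\alpha^{-1}\varphi_0(w)\alpha|_Q\le n+O(\lambda)
\]
for all but a proportion $o(1)$ of the words $w$ in each of $\Omega_n$ and $\Omega_{n+1}$. Call these words \emph{good}.

There is $w\in\Omega_n$ such that $w$ and $aw$ are both good. For each $s\in S\setminus\{a\}$, there is $z\in\Omega_{n-2}$ such that $asz$ and $aaz$ are both good. Since $a=(aw)w^{-1}$ and $asa^{-2}=(asz)(aaz)^{-1}$, we obtain
\[
|\alpha^{-1}\varphi_0(s)\alpha|_Q=O(n)=O(\ell^{1/5})\qquad\text{for all }s\in S.
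\]
Let $\varphi(s)$ be a shortest word for this element. As $Q\subseteq R'$ and $|\alpha|_Q\le K_1\ell$, the endomorphism $\varphi$ is a $C_2$-lift of a conjugate of $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Take $\varphi$ from Lemma~\ref{lem:short}. Apply Lemma~\ref{lem:moment} with $C=C_2$, $\lambda=\ell^{1/3}$, $Q=\emptyset$ and any splitting. Now $G_Q=F$. By part (d), at least $|\C|q^{-4\lambda}$ words of $\C$ are conjugate in $F$ into $H=\varphi(F)$. Each of them labels a closed non-backtracking path in the Stallings core graph $\Gamma$ of $H$, taken without base point~\cite{Stallings}. This graph has $O(\ell)$ vertices, and its degrees lie between $2$ and $2m$. Since $H$ has rank at most $m$,
\[
\sum_{v\in\Gamma}(\deg v-2)\le2m-2.
\]

Suppose $H\ne F$. Then $\Gamma$ is not a single vertex with $m$ loops. If some vertex has degree $2m$, then all other vertices have degree $2$, and at least two edges lead from it to other vertices. Whether or not such a vertex exists, every non-backtracking path of positive length has at most $q^2-1$ non-backtracking extensions by two edges. So $\Gamma$ has $O(\ell(q^2-1)^{\ell/2})$ non-backtracking paths of length $\ell$. This is less than $|\C|q^{-4\lambda}$, a contradiction.

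Thus $\varphi$ is onto, and it is an automorphism because $F$ is Hopfian. By Lemma~\ref{lem:moment}(b), $\|\varphi(r)\|=\ell$ for all but $o(|\C|)$ words $r\in\C$. By Theorem~\ref{thm:kss}, $\varphi$ is a relabelling $\pi$ composed with an inner automorphism. This gives the required form of $\psi$. The last assertion of the theorem follows from Lemma~\ref{lem:moment}(c), since conjugate cyclically reduced words are cyclic permutations of each other.
\end{proof}

\section{Asymmetry: proof of Theorem~\ref{thm:asym}}

Write $r\sim r'$ if $r$ is a cyclic permutation of $r'$ or of $r'^{-1}$.

For (a), fix a relabelling $\pi\ne\mathrm{id}$. The probability that $\pi(r_1)\sim r_j$ for some $j\ne1$ is at most $2\ell N/|\C|=o(1)$. If $\pi(r_1)\sim r_1$, then the two words are matched by one of the $2\ell$ rotations and reflections of the positions. For the identity rotation, $r_1$ must omit a generator moved by $\pi$, which has exponentially small probability. Every other rotation or reflection has at most $\ell/2+1$ orbits, and one letter in each orbit determines $r_1$. This has probability $O(q^{-\ell/2})$.

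So the expected number of $i$ with $\pi(r_i)\sim r_j$ for some $j$ is $o(N)$. By Markov's inequality, a.a.s.\ there are fewer than $N/2$ such $i$ for each of the $2^mm!-1$ choices of $\pi$. Theorem~\ref{thm:rigid} with $R'=R$ now gives $\pi=\mathrm{id}$, and so $\psi$ is inner.

For (b), a.a.s.\ both $R$ and $R'$ lie in $\T$. The probability that $\pi(r_i)\sim r'_j$ for some $\pi$, $i$ and $j$ is $O(\ell N^2/|\C|)=o(1)$. By Theorem~\ref{thm:rigid}, a.a.s.\ there is no non-trivial homomorphism.

For (c), the group $G_R$ depends only on the multiset of relators. So the number of isomorphism classes is at most $\binom{|\C|+N-1}{N}=q^{(1-d+o(1))\ell N}$.

For the lower bound, fix $R'\in\T$. Suppose $R\in\T$ and $G_R\cong G_{R'}$. By Theorem~\ref{thm:rigid}, all but at most $\eps N$ entries of $R$ lie in a set of $O(\ell N)$ words determined by $R'$. The number of such $R$ is at most
\[
2^N\,(O(\ell N))^N\,|\C|^{\eps N}=q^{(d+o(1))\ell N}.
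\]
Since $|\T|=q^{(1+o(1))\ell N}$, there are at least $q^{(1-d-o(1))\ell N}$ classes. \qed

\end{document}
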